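\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\ric}{{\rm Ric}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{ex}[equation]{Example}
\newenvironment{example}{\begin{ex} \em}{\end{ex}}
\newtheorem{rem}[equation]{Remark}
\newenvironment{rmk}{\begin{rem} \em}{\end{rem}}

\begin{document}

\title{Cohomogeneity One Shrinking Ricci Solitons: \\ Quaternionic Blow-Downs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq 1$ we construct a complete, non-K\"ahler, asymptotically conical shrinking gradient Ricci soliton on the quaternionic Hopf line bundle over $\HP^m$. We also construct an expanding soliton on $\R^{4m+4}$ with the same asymptotic cone. Together they form a Ricci flow which contracts $\HP^m$ to a point and then becomes smooth again. This is the quaternionic analogue of the blow-down of Feldman, Ilmanen and Knopf. The proofs use explicit barriers and a topological argument, and involve no numerical computation.
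\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{\bf Introduction}

A gradient Ricci soliton is a complete Riemannian manifold $(M,g)$ together with a function $u$ such that
\begin{equation}\label{GRS}
\ric(g)+{\rm Hess}(u)+\frac{\epsilon}{2}\,g=0
\end{equation}
for some constant $\epsilon$. It is a {\em shrinker} when $\epsilon<0$ and an {\em expander} when $\epsilon>0$. Shrinkers model the formation of singularities in the Ricci flow, and expanders model their resolution. If a shrinker and an expander are asymptotic to the same cone, they fit together into a flow which passes through a singularity.

The basic example is due to Feldman, Ilmanen and Knopf \cite{FIK}. They found a K\"ahler shrinker on the tautological line bundle over $\CP^m$, and matched it with one of Cao's expanders on $\mathbb C^{m+1}$. The resulting flow blows down $\CP^m$. Their shrinker is found by explicit integration, which is possible because of the K\"ahler condition. Further non-compact K\"ahler shrinkers appear in \cite{DW} and \cite{BCCD}, among other places.

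Much less is known outside K\"ahler geometry. Dancer, Hall and Wang \cite{DHW} began a systematic study of the cohomogeneity one shrinker equations. The orbit types they examined include that of the quaternionic Hopf fibration. Their numerical search produced no new compact solitons, and they observed an instability of the equations which makes complete non-compact solutions hard to locate. Angenent and Knopf \cite{AK} later constructed non-K\"ahler shrinkers, and matching expanders, on products $\R^{p+1}\times S^q$ of dimension between $5$ and $9$. Their construction uses an oscillation which is special to those dimensions. A compact non-K\"ahler shrinker in dimension $8$ has recently been found by Buttsworth and Wood \cite{BW} with computer assistance. For the quaternionic Hopf fibration, Ricci-flat metrics were constructed by Bryant and Salamon \cite{BS} and by B\"ohm \cite{B2}, and steady and expanding solitons by Wink \cite{Wi} and Chi \cite{Chi}. To our knowledge the shrinking case has remained open.

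In this paper we show that the whole Feldman--Ilmanen--Knopf picture holds over the quaternions, in every dimension. For each $m\geq1$ the manifold
\[
M_m=\HP^{m+1}\setminus\{{\rm point}\},
\]
which is an $\R^4$-bundle over $\HP^m$, carries an asymptotically conical shrinker (Theorem \ref{shrinker}). It is neither K\"ahler nor locally a product. Its asymptotic cone is also the asymptotic cone of an expander on $\R^{4m+4}$ (Theorem \ref{expander}). Hence the Ricci flow can blow down $\HP^m$ (Theorem \ref{flow}).

In \S1 we set up the equations and derive some identities in which $\epsilon$ does not appear. In \S2 we use them to build a region of phase space whose boundary no trajectory can touch from the inside. This is the main step. In \S3 we apply Wa\.zewski's retract principle \cite{Wa} to obtain a trajectory which never leaves the region. The instability of the equations works in our favour here. In \S4 we use the same principle backwards from infinity to find expanders with a prescribed cone, and in \S5 we assemble the flow.

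\section{\bf The soliton equations for the quaternionic Hopf fibration}

Fix $m\geq1$ and put $n=4m+3$. Write the unit round metric on $S^n$ as $g_V+g_H$, where $g_V$ and $g_H$ are its vertical and horizontal parts for the fibration $S^3\to S^n\to\HP^m$. The group $Sp(m+1)\times Sp(1)$ acts on $M_m$ and on $\R^{n+1}$ with principal orbit $S^n$. We consider invariant metrics
\begin{equation}\label{metric}
g=dt^2+f(t)^2g_V+h(t)^2g_H
\end{equation}
and potentials $u(t)$. Put
\[
L_1=\frac{\dot f}{f},\qquad L_2=\frac{\dot h}{h},\qquad \xi=3L_1+4mL_2-\dot u,\qquad x=\frac{f^2}{h^2}.
\]
The Ricci endomorphism of a principal orbit has eigenvalues
\[
r_1=\frac{2+4mx^2}{f^2},\qquad r_2=\frac{4m+8-6x}{h^2},
\]
and (\ref{GRS}) is equivalent to the system (cf \cite{DHW}, \S5)
\begin{equation}\label{system}
\dot L_i+\xi L_i=r_i+\frac\epsilon2\quad(i=1,2),\qquad
\dot\xi=\frac\epsilon2-3L_1^2-4mL_2^2 .
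\end{equation}
We regard this as a system for $(f,h,L_1,L_2,\xi)$, and recover $u$ by integration.

Let $D=\frac{d^2}{dt^2}+\xi\frac{d}{dt}$, and introduce the scale invariant quantities
\[
P=\dot f,\qquad s=\frac{h\dot h}{f},\qquad Y=P-sx=f(L_1-L_2).
\]
The analogue of $s$ for circle bundles is constant for K\"ahler metrics. It has been used to control $U(2)$-invariant Ricci flows in \cite{IKS} and \cite{Ap}. We also put
\[
\Gamma(x)=f^2(r_1-r_2)=2(1-x)\bigl(1-(2m+3)x\bigr).
\]
The roots $x_1=1/(2m+3)$ and $1$ of $\Gamma$ correspond to the Jensen and round Einstein metrics on $S^n$. Subtracting the equations for the $L_i$ gives
\begin{equation}\label{eqx}
f\dot x=2xY,\qquad f^2D(\log x)=2\Gamma,\qquad f^2Dx=2x\Gamma+4xY^2 .
\end{equation}

\begin{rmk}\label{invariant}
If $Y=0$ and $\Gamma(x)=0$ at some time, then $x$ is constant, by uniqueness for the second equation in (\ref{eqx}).
\end{rmk}

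\begin{lemma}\label{identities}
Every solution of $(\ref{system})$ satisfies
\begin{equation}\label{eqPs}
f^2DP-2fP\dot P=-A,\qquad f^2Ds+2f(P-2sx)\dot s=-B,
\end{equation}
where
\begin{align*}
A&=2P(1-P^2)-4mx^2\bigl((s^2+3)P-4sx\bigr),\\
B&=2s(1-P^2)-4xY(s^2-3)-4mx^2s(s^2-1).
\end{align*}
\end{lemma}

\begin{proof}
The system (\ref{system}) can be written as
\begin{gather*}
Df=\frac{P^2+2+4mx^2}{f}+\frac\epsilon2f,\qquad
D(h^2)=2(4m+8)+4x(s^2-3)+\epsilon h^2,\\
\dot\xi=\frac\epsilon2-\frac{3P^2+4ms^2x^2}{f^2}.
\end{gather*}
For any function $w$ we have $\frac{d}{dt}Dw=D\dot w+\dot\xi\dot w$. Apply this to $w=f$ and to $w=h^2$. In the second case $\dot w=2sf$, and $D(sf)=fDs+2P\dot s+sDf$. After substituting $f\dot x=2xY$, the terms containing $\epsilon$ cancel and we are left with (\ref{eqPs}).
\end{proof}

\begin{example}\label{examples}
The symmetric metric on $\HP^{m+1}$ has $s=-1$ and $P=1-2x$. For $m=1$, the ${\rm Spin}(7)$ metric of \cite{BS} has $s=3$ and $P=1-2x$. In both cases $B=0$, as Lemma \ref{identities} requires. Our barriers will be deformations of the second pair of relations.
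\end{example}

We next recall the initial value problem at the singular orbit $\HP^m\subset M_m$ (cf \cite{EW}, \cite{Bu}, \cite{Wi}). For each $h_0>0$ and $\kappa\in\R$ there is a unique local solution of (\ref{system}) such that $f$ is odd, $h$ and $u$ are even, and
\[
f=t-\kappa t^3+O(t^5),\qquad h=h_0+O(t^2),\qquad \xi=3/t+O(t).
\]
It defines a smooth metric and potential near $\HP^m$, and it depends smoothly on $(h_0,\kappa)$. One way to see this is to take as unknowns
\[
h,\qquad L_2/t,\qquad (L_1-1/t)/t,\qquad (\xi-3/t)/t,\qquad f^{-2}-t^{-2}.
\]
They satisfy an analytic system $t\dot Z=\Phi(Z,t^2)$. The zeros of $\Phi(\cdot,0)$ are parametrised by $(h_0,\kappa)$, and the linearisation there has eigenvalues $0,0,-3,-4,-4$. None of these is positive, so each zero determines one convergent power series in $t^2$.

For such a solution $x$, $s$ and
\[
\psi=\frac{1-P}{x}
\]
are smooth even functions of $t$. When $\epsilon=-2$ their initial values are
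\begin{equation}\label{initial}
x(0)=0,\qquad s(0)=m+2-\tfrac14h_0^2,\qquad \psi(0)=3\kappa h_0^2 .
\end{equation}
We may therefore prescribe any $s(0)<m+2$ and any $\psi(0)$.

Finally, we call a solution {\em asymptotically conical}, with cone
\[
C_{\alpha,\beta}:\quad dt^2+t^2(\alpha^2g_V+\beta^2g_H),\qquad \alpha,\beta>0,
\]
if after a translation of $t$ we have, as $t\to\infty$,
\begin{equation}\label{AC}
\frac ft\to\alpha,\qquad \frac ht\to\beta,\qquad L_i=\frac1t+O(t^{-3}),\qquad \xi=\frac\epsilon2\,t+O(t^{-1}).
\end{equation}
It then follows from (\ref{system}) that $\dot L_i=O(t^{-2})$, so the curvature of $g$ is $O(t^{-2})$.

\section{\bf Barriers}

Let $\sigma(x)$ and $\varphi(x)$ be smooth functions with $\varphi(0)=1$, and define
\begin{align*}
E_\sigma&=B+x\sigma'\,(2\Gamma+8Y^2-4sxY)+4x^2\sigma''Y^2,\\
E_\varphi&=A+2x\varphi'\,(\Gamma-2sxY)+4x^2\varphi''Y^2 .
\end{align*}
Then $E_\sigma/x$ is a smooth function of $(x,s,\psi)$. On the set $P=\varphi(x)$, the quotient $E_\varphi/x^2$ is a smooth function of $(x,s)$, because the terms of first order in $x$ cancel.

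\begin{lemma}\label{touch}
Consider a solution starting at the singular orbit, and a time $t_0\geq0$.
\begin{enumerate}
\item[a.] If $s-\sigma(x)$ and its derivative vanish at $t_0$, then its second derivative there is a positive multiple of $-E_\sigma/x$.
\item[b.] If $(P-\varphi(x))/x$ and its derivative vanish at $t_0$, then its second derivative there is a positive multiple of $-E_\varphi/x^2$, evaluated on $P=\varphi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=s-\sigma(x)$ and $T=P-\varphi(x)$. By (\ref{eqx}) and (\ref{eqPs}),
\[
f^2DS+2f(P-2sx)\dot S=-E_\sigma,\qquad f^2DT-2fP\dot T=-E_\varphi .
\]
This proves both statements when $t_0>0$.

Let $t_0=0$, and recall that $x=t^2/h_0^2+O(t^4)$. If $S=ct^2+O(t^4)$, the first equation gives $12c\,h_0^2=-E_\sigma/x$ at $t=0$. If $T=ct^4+O(t^6)$, the left side of the second equation is $16ct^4+O(t^6)$. On the right side we have
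\[
E_\varphi=E_\varphi|_{P=\varphi}+\bigl(-4+O(x)\bigr)T .
\]
Hence $12c\,h_0^4=-E_\varphi|_{P=\varphi}/x^2$ at $t=0$.
\end{proof}

We shall use the functions
\begin{equation}\label{barriers}
\sigma(x)=\frac{a}{\sqrt{1+kx}},\qquad \varphi(x)=\frac{1-jx}{\sqrt{1+kx}},
\end{equation}
where the constants are
\begin{align*}
&a=3,&&j=2,&&k=\frac{16(m-1)}{2m+5}&&\text{if } m\geq2,\\
&a=3-\delta,&&j=2-\tfrac43\delta,&&k=\tfrac1{10}\delta&&\text{if } m=1,
\end{align*}
and $\delta>0$ is small. In all cases $0<k<8$ and $a<m+2$. Also $\sigma>1$ and $(1-\varphi)/x\geq1$ on $[0,1]$. Let $\mathcal R$ be the compact region of $(x,s,\psi)$-space given by
\begin{equation}\label{region}
0\leq x\leq1,\qquad 0\leq s\leq\sigma(x),\qquad 0\leq\psi\leq\frac{1-\varphi(x)}{x},\qquad Y\geq0 .
\end{equation}
Here $P=1-x\psi$ and $Y=1-x(s+\psi)$. For $x>0$ the condition on $\psi$ says that $\varphi(x)\leq P\leq1$.

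\begin{prop}\label{signs}
In $\mathcal R$ we have $E_\sigma/x<0$ where $s=\sigma(x)$, and $E_\varphi/x^2>0$ where $\psi=(1-\varphi(x))/x$.
\end{prop}

\begin{proof}
Write
\[
v=\frac1{1+kx},\qquad \theta=kxv=1-v,\qquad \ell=1-jx,\qquad s=b\sqrt v,\qquad Y=y\sqrt v .
\]
Then $P=(y+bx)\sqrt v$, and in $\mathcal R$ we have $0\leq b\leq a$ and $y\geq0$. The derivatives of the barriers are given by
\begin{gather*}
x\sigma'=-\tfrac12\theta\sigma,\qquad x^2\sigma''=\tfrac34\theta^2\sigma,\\
x\varphi'=-\sqrt v\,(jx+\tfrac12\theta\ell),\qquad x^2\varphi''=\sqrt v\,(jx\theta+\tfrac34\theta^2\ell).
\end{gather*}
On the first face $b=a$ and $y+ax\geq\ell$. Substitution gives $E_\sigma=\sigma vH$, where
\begin{align*}
H={}&2-2(y+ax)^2-4\Bigl(a-\frac3a\Bigr)xy-4m(a^2-1-k)x^2\\
&+kx^2(8-6x)+kxy\Bigl[\Bigl(\frac{12}a+2av\Bigr)x-v(1+3v)y\Bigr].
\end{align*}
On the second face $y=\ell-bx$, so that $\ell\geq0$. Substitution gives $E_\varphi=x^2\sqrt v\,J$, where
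\begin{align*}
J={}&2j\bigl(8-3j+(j^2-6)x\bigr)+kv\ell\bigl(8-4j+(2j^2-6)x\bigr)+2bvy(2j+kv\ell)\\
&+kv^2y^2(4j+3kv\ell)+4m\bigl[2j-4+(2j+4b)x+v\ell(k+1-b^2)\bigr].
\end{align*}
We must show that $H/x<0$ and $J>0$.

\medskip
{\em The first face when $m\geq2$.} The constant $k$ was chosen so that
\begin{equation}\label{kchoice}
4m(8-k)=32+10k .
\end{equation}
Therefore
\[
H=2-2(y+5x)^2-kx\bigl[v(1+3v)y^2-(4+6v)xy+2x(1+3x)\bigr],
\]
and on this face $y+5x\geq1$.

Suppose that $x\leq\frac15$. Then $v>\frac13$, which implies $(4+6v)^2<64v(1+3v)$. We also have $8x\leq1+3x$. So for $x>0$ the bracket, as a quadratic in $y$, has negative discriminant. At $x=0$ we have $y=v=1$ and the bracket equals $4$. Hence $H/x<0$.

Suppose that $x\geq\frac15$. Since $kx(4+6v)<4kx+6$, we have
\[
H\leq2-50x^2-2kx^2-2y^2+(4kx-14)xy .
\]
This is negative if $kx\leq\frac72$. If $kx>\frac72$, then $x>\frac7{16}$, and the last two terms add up to at most $-2y^2+18xy\leq\frac{81}2x^2$. In that case $H<2-2kx^2<2-7x<0$.

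\medskip
{\em The second face when $m\geq2$.} With $j=2$ the formula for $J$ becomes
\[
J=8(1-x)+2\theta\ell+2bvy(4+kv\ell)+kv^2y^2(8+3kv\ell)+16m(1+b)x+4mv\ell(k+1-b^2).
\]
Since $y=\ell-bx$, this is a quadratic in $b$. Its leading coefficient is
\[
-8xv^2+v\ell(3\theta^2-2\theta-4m)<0 .
\]
So it suffices to consider the ends of the interval $0\leq b\leq\min(3,\ell/x)$. At $b=0$ it is clear that $J>0$.

Let $x\leq\frac15$ and $b=3$, so that $y=1-5x\leq\ell$. By (\ref{kchoice}),
\[
J=8\theta(1+7x)+2\theta\ell+64(m-1)x+kv\bigl[vy(6\ell+8y)+3kv^2y^2\ell-10\ell\bigr].
\]
Equation (\ref{kchoice}) also gives $64(m-1)=224k/(8-k)\geq28k$. Hence
\[
\frac J{kv}\geq8x(1+7x)+2x\ell+28x(1+kx)+vy(6\ell+8y)+3kv^2y^2\ell-10\ell .
\]
Now $v=1-kxv$, and
\[
xvy(6\ell+8y)\leq14xvy\ell\leq3v^2y^2\ell+28x^2 .
\]
It follows that
\[
\frac J{kv}\geq8x(1+7x)+2x\ell+28x+y(6\ell+8y)-10\ell=4-64x+312x^2>0 .
\]

Let $\frac15\leq x\leq\frac12$ and $b=\ell/x\leq3$. Then $y=0$ and $(1+b)x=1-x$, so by (\ref{kchoice})
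\[
J\geq(8+16m)(1-x)-(32+10k)v\ell .
\]
Here $v\leq5/(5+k)$, so $(32+10k)v<50$. Moreover $\ell\leq\frac34(1-x)$. As $8+16m\geq40$, we conclude that $J>0$.

\medskip
{\em The case $m=1$.} On the first face write $y=1-(a+j)x+x\eta$. Then $\eta\geq0$ is bounded independently of $\delta$, and $H/x$ is a smooth function of $(x,\eta,a,j,k)$. At $(a,j,k)=(3,2,0)$ it equals $-4\eta-2x\eta^2$. When also $\eta=0$, its partial derivatives with respect to $a$, $j$ and $k$ are
\[
-\tfrac{16}3(1-2x),\qquad 4,\qquad -4+62x-156x^2 .
\]
Its derivative with respect to $\delta$ there is therefore $-\frac25-\frac{67}{15}x-\frac{78}5x^2$. Thus
\[
H/x\leq-4\eta-\tfrac25\delta+O(\delta\eta+\delta^2),
\]
which is negative for small $\delta$.

On the second face, $J=4(1+b)(3-b)$ when $(j,k)=(2,0)$. When also $b=3$, the partial derivatives of $J$ with respect to $b$, $j$ and $k$ are
\[
-16,\qquad 12-32x,\qquad 18-120x+312x^2 .
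\]
Write $b=a-\zeta$, where $0\leq\zeta\leq a$. The derivative of $J$ with respect to $\delta$ at $\delta=\zeta=0$ is then $\frac95+\frac{92}3x+\frac{156}5x^2$. Thus
\[
J\geq4\zeta+\tfrac95\delta+O(\delta\zeta+\delta^2),
\]
which is positive for small $\delta$.
\end{proof}

\section{\bf Existence of shrinkers}

In this section $\epsilon=-2$. Let $\Pi$ be the rectangle in which $\mathcal R$ meets the plane $x=0$. As $a<m+2$, it follows from (\ref{initial}) that each point of $\Pi$ is the initial value $(s(0),\psi(0))$ of a solution. We call the six sets
\[
x=1,\qquad Y=0,\qquad s=0,\qquad s=\sigma,\qquad \psi=0,\qquad \psi=(1-\varphi)/x
\]
the {\em faces} of $\mathcal R$.

\begin{lemma}\label{exit}
Suppose that a trajectory starting in $\Pi$ first meets a face of $\mathcal R$ at a time $t_0\geq0$. Then it lies outside $\mathcal R$ at all times slightly larger than $t_0$. Moreover, if $x(t_0)=1$ then $Y(t_0)>0$.
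\end{lemma}

\begin{proof}
The last statement follows from Remark \ref{invariant}, and it shows that the face $x=1$ is crossed transversally.

Suppose that $Y(t_0)=0$. Then $t_0>0$ and $\dot Y(t_0)\leq0$. By (\ref{eqx}) we have $f\dot Y=\Gamma$ at $t_0$, and $\Gamma\neq0$ there by Remark \ref{invariant}. So $Y$ becomes negative.

We may now assume that $Y(t_0)>0$, so that $P>0$ and $sx<1$ at $t_0$. Let $F$ be one of the functions
\[
s,\qquad \sigma-s,\qquad (1-P)/x,\qquad (P-\varphi)/x
\]
which vanishes at $t_0$. Then $\dot F(t_0)\leq0$, where for $t_0=0$ we use that $F$ is even. It is enough to show that $\ddot F(t_0)<0$ if $\dot F(t_0)=0$. For the second and fourth functions this follows from Lemma \ref{touch} and Proposition \ref{signs}.

For the other two we apply Lemma \ref{touch} to the constant barriers $0$ and $1$. Where $s=0$ we have $B/x=12P>0$. Where $P=1$ we have
\[
A/x^2=-4m(s^2+3-4sx).
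\]
This is negative. Indeed $s^2+3-4sx>s^2-1\geq0$ if $s\geq1$, while $s^2+3-4sx\geq(1-s)(3-s)>0$ if $s<1$.
\end{proof}

\begin{prop}\label{trapped}
There is a trajectory starting in $\Pi$ which is defined for all $t>0$ and lies in the interior of $\mathcal R$ for all $t>0$.
\end{prop}

\begin{proof}
Suppose that every trajectory starting in $\Pi$ meets a face. By Lemma \ref{exit} and continuous dependence on initial values, the first time $t_0$ at which it does so is a continuous function on $\Pi$. This function vanishes on $\partial\Pi$.

If $x<1$, the point $(x,\frac12,\frac12)$ lies on no face of $\mathcal R$. If $x=1$, it has $Y=0$, so by Lemma \ref{exit} it is not a point of exit. Hence
\[
(s(0),\psi(0))\longmapsto(s(t_0),\psi(t_0))
\]
is a continuous map from $\Pi$ to $\R^2\setminus\{(\frac12,\frac12)\}$ which is the identity on $\partial\Pi$. This is impossible, because $(\frac12,\frac12)$ is an interior point of $\Pi$.

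So some trajectory meets no face for as long as it exists. Along it $f$ and $h$ are increasing and have bounded derivatives. Therefore $L_1$, $L_2$ and $\dot\xi$ are bounded away from $t=0$, and the solution exists for all time.
\end{proof}

We can now prove the main result.

\begin{thm}\label{shrinker}
For every $m\geq1$ there is a complete shrinking gradient Ricci soliton on $M_m=\HP^{m+1}\setminus\{{\rm point}\}$ which is invariant under $Sp(m+1)\times Sp(1)$. It is asymptotic to a cone $C_{\alpha,\beta}$ with
\[
\frac1{2m+3}<\frac{\alpha^2}{\beta^2}<1 .
\]
It is not K\"ahler and is not locally a Riemannian product.
\end{thm}

\begin{proof}
The trajectory of Proposition \ref{trapped} defines a complete smooth soliton on $M_m$. Along it $f$, $h$ and $x$ are strictly increasing.

Let $\rho>0$ satisfy $\dot\rho=\xi\rho$. Since $\dot\xi\leq-1$, the function $\rho$ has Gaussian decay. The $L_i$ are bounded for large $t$, so integrating (\ref{system}) from infinity gives
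\begin{equation}\label{integral}
L_i(t)=\frac1{\rho(t)}\int_t^\infty(1-r_i)\,\rho .
\end{equation}
As $\xi$ is decreasing and $r_i>0$, we obtain $0<L_i\leq1/|\xi|=O(t^{-1})$ for large $t$. Hence $\xi=-t+O(t^{-1})$ after a translation of $t$, and so
\[
\frac1{\rho(t)}\int_t^\infty\rho=\frac1t+O(t^{-3}).
\]

At the singular orbit $\rho L_2$ tends to zero. By (\ref{integral}), the integral of $(1-r_2)\rho$ over the whole trajectory is therefore zero. But $r_2=(4m+8-6x)/h^2$ is strictly decreasing, so its limit at infinity is less than $1$. It now follows from (\ref{integral}) that $tL_2$ is bounded below by a positive constant for large $t$. Thus $h$, and also $f$, grows at least like a positive power of $t$.

We then have $r_i=O(t^{-c})$ for some $c\in(0,1)$, and (\ref{integral}) gives $L_i=t^{-1}+O(t^{-1-c})$. So $f/t$ and $h/t$ have positive limits $\alpha$ and $\beta$. In particular $r_i=O(t^{-2})$, and one more application of (\ref{integral}) proves (\ref{AC}).

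Next we locate $x_\infty=\alpha^2/\beta^2$. By (\ref{integral}),
\[
0<L_1-L_2=-\frac1{\rho(t)}\int_t^\infty\frac{\Gamma(x)}{f^2}\,\rho .
\]
So $\Gamma(x)$ is negative somewhere, which implies $x_\infty>x_1$. Since $x$ is increasing and $-\Gamma(x)\leq C(1-x)$, the same formula gives $\dot x\leq Ct^{-3}(1-x)$ for large $t$. Hence $x_\infty<1$.

If $g$ were K\"ahler, then ${\rm grad}\,u$ would be real holomorphic, and its zero set would be a complex subvariety. As $u$ is analytic and not constant, $\HP^m$ is a component of this set. So $\HP^m$ would be K\"ahler, which is impossible since $b_2(\HP^m)=0$.

Finally, $g$ is analytic and $M_m$ is simply connected, so a local product decomposition would be global. The curvature decays at infinity, so a factor complementary to a non-compact factor is flat. It is then Euclidean, hence itself non-compact, and the other factor is flat too. This is impossible, because $M_m$ is not contractible.
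\end{proof}

\section{\bf Expanders with a prescribed cone}

Families of expanders on $\R^{4m+4}$ were constructed in \cite{Chi}. For our purpose we need to prescribe the asymptotic cone. Results of that kind are known for positively curved cones \cite{De} and in dimension four \cite{BC}. Here we give a direct argument, by integrating inwards from infinity.

In this section $\epsilon=2$. We use the variables
\[
p=hL_1,\qquad Q=hL_2=\dot h,\qquad \Xi=h\xi,
\]
and a new independent variable $\tau$ with $\frac d{d\tau}=h\frac d{dt}$. A prime now denotes $\frac{d}{d\tau}$. The system (\ref{system}) becomes
\begin{equation}\label{tausystem}
\begin{gathered}
h'=Qh,\qquad x'=2x(p-Q),\qquad \Xi'=Q\Xi-3p^2-4mQ^2+h^2,\\
p'=(Q-\Xi)p+\frac{2+4mx^2}{x}+h^2,\qquad Q'=(Q-\Xi)Q+4m+8-6x+h^2 .
\end{gathered}
\end{equation}
Differentiating the last equation, as in Lemma \ref{identities}, gives
\begin{equation}\label{eqQ}
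h^2DQ-2hQ\dot Q=Q\bigl(3p^2+(4m-1)Q^2-4m-8+6x\bigr)+12x(Q-p).
\end{equation}

Fix $\alpha,\beta>0$ such that $x_\infty=\alpha^2/\beta^2$ lies in $(x_1,1)$, and choose $Q_0>\max(3,\beta)$.

\begin{prop}\label{inwards}
There is a solution of $(\ref{system})$ which is asymptotic to $C_{\alpha,\beta}$ and which satisfies
\begin{equation}\label{triangle}
0\leq p\leq Q\leq Q_0,\qquad x_\infty\leq x\leq1
\end{equation}
on its whole maximal interval of existence $(t_-,\infty)$.
\end{prop}

\begin{proof}
Let $T$ be large. At $t=T$ we prescribe $f=\alpha T$, $h=\beta T$ and $\xi=T$, and we let $(p,Q)$ range over the triangle $\Delta=\{0\leq p\leq Q\leq Q_0\}$. We follow these solutions as $t$ {\em decreases}. While $p\leq Q$, the function $x$ does not decrease in this direction, so $x\geq x_\infty$.

We claim that a trajectory leaves the region $\{(p,Q)\in\Delta,\ x\leq1\}$ immediately after it first meets the boundary. There are four cases.
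\begin{itemize}
\item At $p=0$ we have $p'>0$.
\item At $p=Q$ with $x<1$ we have $(p-Q)'=\Gamma(x)/x<0$.
\item At $x=1$ we have $p<Q$ by Remark \ref{invariant}, so $x'<0$.
\item At $Q=Q_0$ we have $\dot Q\leq0$. If $t=T$, this is because $\dot Q=(\beta-Q_0)T+O(T^{-1})$. If $\dot Q=0$, then $\ddot Q>0$ by (\ref{eqQ}).
\end{itemize}
This proves the claim.

The point $(p,Q)=(x,1)$ is interior to $\Delta$ if $x<1$, and lies on the side $p=Q$ if $x=1$. So no trajectory exits at such a point. If every trajectory left the region, the value of $(p-x,Q-1)$ at the time of exit would be a continuous map $\Delta\to\R^2\setminus\{0\}$ with degree one on $\partial\Delta$. This is impossible. Hence for each large $T$ there is a solution satisfying (\ref{triangle}) at all times $t\leq T$ for which it exists.

We now estimate these solutions uniformly in $T$. Let $t_1$ be a large constant, and suppose that $h\geq\frac12\beta t$ on $[t',T]$, where $t'\geq t_1$. By (\ref{triangle}) the solution extends to $[t'-1,T]$, with $h\geq\frac13\beta t$ and with $f$ comparable to $h$. On that interval $L_i=O(t^{-1})$ and $r_i=O(t^{-2})$, so $\xi=t+O(t^{-1})$. For $t\in[t',T]$, integrating the linear equation $\dot L_i+\xi L_i=1+r_i$ from $t-1$ to $t$ gives $L_i=t^{-1}+O(t^{-3})$. Therefore
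\[
f=\alpha t\bigl(1+O(t^{-2})\bigr),\qquad h=\beta t\bigl(1+O(t^{-2})\bigr)
\]
on $[t',T]$. For large $t_1$ this improves the assumed bound on $h$, so the estimates hold on all of $[t_1,T]$.

As $T\to\infty$, a subsequence converges to a solution satisfying (\ref{AC}). By continuous dependence on initial values, the limit satisfies (\ref{triangle}) wherever it is defined.
\end{proof}

\begin{thm}\label{expander}
Let $m\geq1$, and let $\alpha,\beta>0$ satisfy $\frac1{2m+3}<\alpha^2/\beta^2<1$. Then there is a complete expanding gradient Ricci soliton on $\R^{4m+4}$, invariant under $Sp(m+1)\times Sp(1)$, which is asymptotic to $C_{\alpha,\beta}$.
\end{thm}

\begin{proof}
We show that the solution of Proposition \ref{inwards} closes up smoothly at a point as $t\to t_-$.

First, $h\to0$. Otherwise $f$ and $h$ have positive limits and the $L_i$ are bounded. Then $\dot\xi$ is bounded, so $t_-=-\infty$. The $L_i$ are integrable near $-\infty$, so $\xi\to-\infty$. But then $\dot L_2\geq1$ for very negative $t$, which contradicts $L_2\geq0$. Since $Q\leq Q_0$, it also follows that $\tau\to-\infty$ as $t\to t_-$.

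Next, $\Xi$ is bounded as $\tau\to-\infty$. Indeed
\[
(\Xi+Q)'=4m+8-6x+2h^2-3p^2-(4m-1)Q^2
\]
is bounded. If $\Xi(\tau_0)$ were very negative, we would have $\Xi\leq0$, and hence $Q'>1$, on $[\tau_0-Q_0,\tau_0]$. This contradicts $0\leq Q\leq Q_0$. If $\Xi(\tau_0)$ is very large, then $\Xi$ is large on $[\tau_0-1,\tau_0]$. The equation for $Q$ then gives $p\leq Q<1$ at $\tau_0$, so that $(\Xi+Q)'(\tau_0)>0$. Thus $\Xi+Q$ cannot become large as $\tau$ decreases.

We now have $Q'\geq1-CQ$ near $\tau=-\infty$, so $Q$ is bounded below there by a positive constant. Hence $h$ decays exponentially as $\tau\to-\infty$, and $t_-$ is finite. Put
\[
K=\xi^2-3L_1^2-4mL_2^2-3r_1-4mr_2 .
\]
By (\ref{system}), $K'=2(\Xi-3p-4mQ)$. This is bounded, so $h^2K\to0$.

Consider the limit set of the trajectory of (\ref{tausystem}) as $\tau\to-\infty$. It is compact and invariant. Since $x$ is monotone, it is constant on this set. So $p=Q$ and $\Gamma(x)=0$ there, and $x=1$ because $x\geq x_\infty>x_1$. On the limit set we therefore have
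\[
\Xi^2=n(Q^2+n-1),\qquad Q'=Q^2+n-1-\Xi Q .
\]
If $\Xi<0$ then $Q'\geq n-1$, which is impossible on a bounded orbit. So $\Xi>0$, and $Q'$ has the sign of $1-Q$. The only complete orbit which stays in a compact subset of $\{Q>0\}$ is then $Q\equiv1$. Thus
\[
(h^2,x,p,Q,\Xi)\to(0,1,1,1,n).
\]

The linearisation at this equilibrium is block triangular. The block for $h^2$ has eigenvalue $2$, that for $(x,p-Q)$ has eigenvalues $2$ and $-n-1$, and that for $(Q,\Xi)$ has eigenvalues $2$ and $1-n$. The equilibrium is therefore hyperbolic, and our trajectory lies in its unstable manifold. With $r=t-t_-$ we obtain, for every $c>0$,
\[
\dot f-1,\ \dot h-1=O(r^{2-c}),\qquad \ddot f,\ \ddot h,\ \dot u=O(r^{1-c}),\qquad \ddot u=O(r^{-c}).
\]
Regard $r$ as the radial coordinate on $\R^{n+1}$. Then $g$ and $u$ extend over the origin, and they are of class $W^{2,q}$ there for every $q<\infty$. They satisfy (\ref{GRS}) and its consequence
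\[
\Delta_g u-|du|^2-\epsilon u={\rm constant}.
\]
In harmonic coordinates \cite{DK}, Schauder estimates applied alternately to these two equations show that $g$ and $u$ are smooth.
\end{proof}

\section{\bf The flow through the singularity}

Let $(g,u)$ be a soliton with $\epsilon\neq0$, and let the time variable $\vartheta$ have the sign of $\epsilon$. If $\Phi_\vartheta$ is generated by the vector field ${\rm grad}\,u/(\epsilon\vartheta)$, then
\[
g(\vartheta)=\epsilon\vartheta\,\Phi_\vartheta^*g
\]
is a Ricci flow. For an asymptotically conical soliton, (\ref{AC}) gives $\dot u=-\frac\epsilon2t+O(t^{-1})$. So along each integral curve outside the singular orbit that tends to infinity as $\vartheta\to0$, the quantity $t\sqrt{\epsilon\vartheta}$ has a positive limit. This limit is the radial coordinate on the cone.

It follows from (\ref{AC}) that $g(\vartheta)$, based at a point of the singular orbit, converges to $C_{\alpha,\beta}$ in the pointed Gromov--Hausdorff sense as $\vartheta\to0$. The curvature decays quadratically, so by Shi's estimates the convergence is smooth away from the vertex, up to diffeomorphisms. We apply this to the shrinker of Theorem \ref{shrinker}, and to the expander which Theorem \ref{expander} provides for the same cone.

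\begin{thm}\label{flow}
For every $m\geq1$ there is a family of complete metric spaces $(X_\vartheta)_{\vartheta\in\R}$, continuous in the pointed Gromov--Hausdorff topology, with the following properties.
\begin{enumerate}
\item[a.] For $\vartheta<0$ it is a self-similar Ricci flow on $\HP^{m+1}\setminus\{{\rm point}\}$, in which $\HP^m$ shrinks to a point as $\vartheta\to0$.
\item[b.] $X_0$ is a cone over a non-round homogeneous metric on $S^{4m+3}$.
\item[c.] For $\vartheta>0$ it is a self-similar Ricci flow on $\R^{4m+4}$.
\end{enumerate}
From both sides, the convergence to $X_0$ is smooth away from the vertex. \hfill$\Box$
\end{thm}

\begin{rmk}
Stolarski \cite{St} has shown that every asymptotically conical gradient shrinker models a finite time singularity of a Ricci flow on some closed manifold. The solitons of Theorem \ref{shrinker} therefore occur as singularity models for closed manifolds, in every dimension $4m+4\geq8$.
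\end{rmk}

\begin{rmk}
The argument gives existence only. We do not know whether the trajectory in Proposition \ref{trapped} is unique, or whether the shrinker is stable. The barriers (\ref{barriers}) are specific to the quaternionic case, and we make no claim about the octonionic Hopf fibration.
\end{rmk}

\end{document}
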